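\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\na}{\nabla}
\newcommand{\Lie}{\mathcal L}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Asymptotic self-similarity of conical Ricci flows]{Asymptotic self-similarity of Ricci flows with conical ends or conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the blow-downs of an immortal Ricci flow on an asymptotically conical manifold are gradient expanding solitons. The same is shown, under a volume bound, for the forward tangent flows at an isolated conical singularity. No sign or bound is imposed on the curvature. The results hold along every sequence of times if the initial metric approaches the cone at a polynomial rate, and along a set of times of logarithmic density one in general. As an application, all asymptotically conical expanding solitons and expanding breathers are gradient solitons. We also obtain an exact monotonicity formula for Ricci flows coming out of a cone.
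\end{abstract}

\maketitle

\section{Introduction}
A connected Riemannian manifold $(M^n,g)$, $n\geq2$, is an expanding Ricci soliton, or expander, if
\begin{equation}\label{soliton}
\Ric+\tfrac12\Lie_Xg+\tfrac12g=0
\end{equation}
for some vector field $X$. It is gradient if (\ref{soliton}) can be solved with $X=\na f$. Throughout, $S$ is the scalar curvature and $\Delta_f=\Delta-\na f\cdot\na$. A cone is the manifold $(0,\infty)\times\Sigma$ with metric $g_C=dr^2+r^2g_\Sigma$, where $(\Sigma,g_\Sigma)$ is smooth, closed and possibly disconnected. Its connection is denoted by $\na_C$.

Expanders generate solutions of the Ricci flow $\partial_tg=-2\Ric$ which are self-similar forward in time. Backward in time, Perelman's monotonicity formulas \cite{P} force rescaled flows to become self-similar: tangent flows at a singularity are gradient shrinkers \cite{N,EMT,Ba}. The forward problem asks whether gradient expanders model the flow in the same way, both as it leaves a conical singularity and, on a manifold with conical ends, as $t\to\infty$. Schulze and Simon gave an answer under a positivity condition.

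\begin{thm}\cite{SS}
The Ricci flow of a complete noncompact manifold with bounded nonnegative curvature operator and Euclidean volume growth is immortal, and its blow-downs subconverge to a gradient expander coming out of the asymptotic cone.
\end{thm}

Chan, Lee and Peachey \cite{CLP} treated weakly PIC1 cones. Gianniotis and Schulze \cite{GS} built flows from positively curved conical singularities by gluing in expanders. In general, however, a flow coming out of a cone need not be self-similar, as Deruelle, Ozuch and Schulze recently showed \cite{DOS}. Only an asymptotic statement can therefore hold.

The obstacle to such a statement is that the expander entropy of Feldman, Ilmanen and Ni \cite{FIN} carries the weight $e^{r^2/4t}$ and diverges on a conical end. For mean curvature flow, Ilmanen proposed to work with differences of divergent entropies; see \cite{DS1} and the forward monotonicity formula of Bernstein and Wang \cite{BW}. For Ricci flow, Deruelle and Schulze \cite{DS2} defined the relative entropy of two gradient expanders with the same cone. To our knowledge, the forward problem has remained open for general cones, where no expander is known in advance.

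Our approach comes from the proof of the following result of Chan.

\begin{thm}\cite[Theorem 6]{Chan}
On a complete noncompact gradient expander of dimension $n\geq3$ with proper potential and bounded scalar curvature, $\liminf_{x\to\infty}d(x,p_0)^2S(x)\geq0$ implies $S\geq0$ everywhere.
\end{thm}

Chan first uses a barrier for the drift Laplacian, going back to Deruelle \cite{D}, to improve weak decay at infinity to Gaussian decay. This permits a global integration by parts, in which the only curvature bound needed on the compact part is $S\geq-\frac n2$. We apply these two steps to the failure of a Ricci flow to be a gradient expander.

\begin{definition}\label{def1}
Let $(M,g(t))$ be a smooth Ricci flow with complete time slices. We consider two situations.

$(\infty)$ The flow is defined for $t\in[0,\infty)$ and $g_0=g(0)$ is \emph{asymptotically conical}. That is, $M$ is the union of a compact domain $\Omega$ and $[1,\infty)\times\Sigma$, glued along $\partial\Omega=\{r=1\}$, and
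\begin{equation}\label{conical}
r^k|\na_C^k(g_0-g_C)|\to0\quad\text{for all }k\geq0
\end{equation}
as $r\to\infty$. We set $\Omega_\lambda=M\setminus\{r>\lambda\}$.

$(0)$ The flow is defined for $t\in(0,T]$ and \emph{emerges from a conical singularity}. That is, a compact domain $\Omega\subset M$ contains a collar $(0,1]\times\Sigma$ of $\partial\Omega=\{r=1\}$ on which the flow extends smoothly to $t=0$, and $g_0=g(0)$ satisfies (\ref{conical}) as $r\to0$. We set $\Omega_\lambda=\Omega\setminus\{r>\lambda\}$.

We say that $g_0$ \emph{has a rate} if, for some $\beta>0$, the quantities in (\ref{conical}) are $O(r^{-\beta})$ in case $(\infty)$, or $O(r^\beta)$ in case $(0)$.
\end{definition}

\begin{definition}\label{def2}
Let $t_i\to\infty$ in case $(\infty)$ and $t_i\to0$ in case $(0)$. A connected, possibly incomplete, manifold $(N^n,g_\infty)$ is a \emph{rescaled limit at radius $\rho$} along $t_i$ if there are $o\in N$, $\e>0$ and embeddings $\Phi_i$ of an open exhaustion of $N$ into $M$ such that $r(\Phi_i(o))/\sqrt{t_i}\to\rho$, and $t_i^{-1}\Phi_i^*g(t_it)$ converges locally smoothly on $N\times[1-\e,1]$ to a flow equal to $g_\infty$ at $t=1$.
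\end{definition}

Our first main result concerns large times.

\begin{thm}\label{blowdown}
Let $(M,g(t))$, $t\in[0,\infty)$, be a complete Ricci flow with asymptotically conical initial metric $g_0$. There is a constant $\rho_0$ such that the following hold.
\begin{enumerate}
\item If $g_0$ has a rate, then every rescaled limit at a radius $\rho>\rho_0$, along any sequence $t_i\to\infty$, is a gradient expander.
\item In general, the same is true whenever the numbers $|\log t_i|$ lie in a certain subset of $[0,\infty)$ of density one.
\end{enumerate}
\end{thm}

The second concerns the resolution of a singularity.

\begin{thm}\label{blowup}
Let $(M,g(t))$, $t\in(0,T]$, be a complete Ricci flow emerging from a conical singularity, and suppose that
\begin{equation}\label{vol}
\limsup_{t\to0}t^{-n/2}\Vol_{g(t)}(\Omega_{\sqrt t})<\infty.
\end{equation}
Then both conclusions of Theorem \ref{blowdown} hold for sequences $t_i\to0$.
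\end{thm}

\begin{remark}
Since $\partial_tdv=-S\,dv$, condition (\ref{vol}) holds if $S$ is bounded below and $\Vol_{g(t)}(\Omega)\to\Vol_{g_0}((0,1]\times\Sigma)$ as $t\to0$.
\end{remark}

\begin{remark}
The rescaled flows are allowed to degenerate. The theorems then describe the smooth part of the limit that is connected to the conical region. We do not prove that the limit is independent of the sequence.
\end{remark}

Under a scale-invariant curvature bound the limits are complete.

\begin{cor}\label{typeIII}
In Theorem \ref{blowdown} or \ref{blowup}, suppose that $g_0$ has a rate and that $t|\Rm|$ is bounded. For any sequence $t_i$ as above and any points $x_i$ with $r(x_i)=\rho\sqrt{t_i}$, $\rho>\rho_0$, the flows $(M,t_i^{-1}g(t_it),x_i)$ subconverge to the self-similar flow of a complete gradient expander. This expander has an end asymptotic to a component of the cone.
\end{cor}

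An expanding breather is a complete Ricci flow of bounded curvature on $[t_1,t_2]$ with $g(t_2)=\alpha\varphi^*g(t_1)$, for some $\alpha>1$ and some diffeomorphism $\varphi$. On closed manifolds these are Einstein; see \cite{P}. On noncompact manifolds there are breathers which are not solitons \cite{T} and expanders which are not gradient \cite{L}. In the asymptotically conical setting, Bamler and Chen \cite{BC} showed that the gradient property persists under deformations. We show that it is automatic.

\begin{thm}\label{breather}
An expanding breather with asymptotically conical initial metric is a gradient expanding soliton. In particular, if an asymptotically conical metric satisfies (\ref{soliton}), then $X$ is the sum of a gradient and a Killing field.
\end{thm}

\begin{remark}
No rate is required here, and nothing is assumed about $\varphi$ or $X$ at infinity.
\end{remark}

Finally, a flow as in case $(0)$ \emph{comes out of the cone} if $M=\Omega\cup([1,\infty)\times\Sigma)$ and the flow attains the initial value $g_C$ smoothly on all of $(0,\infty)\times\Sigma$. For these flows the monotonicity behind the above results is exact.

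\begin{thm}\label{entropy}
Let $(M,g(t))$ come out of a cone. For each $t$ there is a solution $f=-\frac{r^2}{4t}+O(1)$ of $t(2\Delta f-|\na f|^2+S)=f$ for which
$$\int_M\big(t(S+|\na f|^2)-f-1\big)t^{-n/2}e^{-f}dv$$
has a finite renormalized value $\W(t)$, defined in (\ref{Wdef}). The function $\W$ is bounded above, and
$$\W(t_2)-\W(t_1)=\int_{t_1}^{t_2}2t\int_M\Big|\Ric+\na^2f+\frac g{2t}\Big|^2t^{-n/2}e^{-f}dv\,dt.$$
\end{thm}

Section 2 contains the Gaussian estimates in the conical region. Theorems \ref{blowdown} and \ref{blowup} and Corollary \ref{typeIII} are proved in Section 3. Sections 4 and 5 are devoted to Theorems \ref{breather} and \ref{entropy}.

\section{Preliminaries}
For a metric $g$, a vector field $X$ and a function $f$, put
\begin{gather*}
K(g,X)=\Ric+\tfrac12\Lie_Xg+\tfrac12g,\qquad E(g,f)=K(g,\na f),\\
P(g,f)=2\Delta f-|\na f|^2+S-f.
\end{gather*}
The contracted Bianchi identity gives
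\begin{equation}\label{bianchi}
\dv(e^{-f}E)=\tfrac12e^{-f}dP.
\end{equation}
On a compact manifold with boundary, let
\begin{equation}\label{I}
I(g,f)=\int(S+|\na f|^2-f-1)e^{-f}dv=\int\big((P-1)e^{-f}+2\Delta e^{-f}\big)dv.
\end{equation}
This is the functional of \cite{FIN} without the mass constraint. Suppose that $\delta g=h$ vanishes near the boundary and $\delta f=\phi$ vanishes on it. Then the computation in \cite[Section 1]{P} yields
\begin{equation}\label{variation}
\delta I=\int\Big(-\langle E,h\rangle+\big(\tfrac12\tr h-\phi\big)P\Big)e^{-f}dv.
\end{equation}

From now on $g(t)$ is as in Definition \ref{def1}, and constants may depend on this flow. By Chen \cite[Corollary 2.3]{Chen},
\begin{equation}\label{Slower}
S\geq-\frac n{2t}.
\end{equation}

\begin{lma}\label{exterior}
There are constants $\Lambda\geq1$, $r_0$ and $C_k$ such that
\begin{equation}\label{ext}
\tfrac12g_C\leq g(t)\leq2g_C,\quad|\Rm|\leq C_0r^{-2},\quad|\na_C^k(g(t)-g_0)|\leq C_k\,t\,r^{-2-k}
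\end{equation}
wherever $r^2\geq\Lambda t$, provided that $r\geq r_0$ in case $(\infty)$ and $r\leq r_0$ in case $(0)$. For a flow coming out of the cone, the restriction involving $r_0$ is unnecessary.
\end{lma}

\begin{proof}
We use pseudolocality in the following form. If a complete flow initially satisfies $|\Rm|\leq\ell^{-2}$ on $B(x,\ell)$ and $\Vol B(x,\ell)\geq v\ell^n$, then $|\Rm|(x,t)\leq(\e\ell)^{-2}$ for $t\leq(\e\ell)^2$, where $\e=\e(n,v)$. This follows from Perelman's theorem \cite[Section 10]{P} and Chen's local estimate \cite[Section 3]{Chen}. Perelman's theorem is proved in \cite{CTY} for complete flows of bounded curvature, and in \cite[Corollary 5.1]{HP} for all complete flows.

Apply this with $\ell=c\,r(x)$ for a small constant $c$. In case $(0)$, start the flow at a positive time and let that time tend to zero. We obtain the curvature bound. Shi's estimates with initial derivative bounds \cite[Theorem 3.29]{MT} give $|\na^k\Rm|\leq C_kr^{-2-k}$. Integrating the flow equation and enlarging $\Lambda$ gives the rest.
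\end{proof}

Let $\delta_\lambda(r,y)=(\lambda r,y)$ and $g^\lambda(t)=\lambda^{-2}\delta_\lambda^*g(\lambda^2t)$. By (\ref{ext}), along some sequence $\lambda\to\infty$ in case $(\infty)$, or $\lambda\to0$ in case $(0)$, these flows converge to a Ricci flow $g^*(t)$ on $\{r^2\geq\Lambda t\}$. It satisfies (\ref{ext}) with $g^*(0)=g_C$. We fix one such limit and a large constant $R_0\geq100\sqrt\Lambda$, and put
$$g_*=g^*(1),\qquad X=-\tfrac12r\partial_r\qquad\text{on }\{r\geq R_0\}.$$

Next let $\bar M=\Omega\cup([1,\infty)\times\Sigma)$ and $M_L=\bar M\setminus\{r>L\}$, and write $t=e^s$. By reparametrizing a collar we obtain a smooth family of diffeomorphisms $\psi_s$ which equal $\delta_{e^{s/2}}$ on $\{r\geq1\}$. They map $\bar M$ onto $M$ in case $(\infty)$, and $M_{e^{-s/2}}$ onto $\Omega$ in case $(0)$. The metrics $g_s=e^{-s}\psi_s^*g(e^s)$ satisfy
\begin{equation}\label{rescaled}
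\partial_sg_s=-2K(g_s,X_s),\qquad S_{g_s}\geq-\frac n2,
\end{equation}
where $X_s$ is a smooth vector field equal to $X$ on $\{r\geq1\}$. Except in Section 5, we consider only large $|s|$, with $s>0$ in case $(\infty)$ and $s<0$ in case $(0)$.

We call a tensor $T$ on an annulus in $\{r\geq R_0\}$ \emph{small} if
$$|\na_C^kT|\leq C_{k,a}e^{-ar^2}\quad\text{for all }k\geq0\text{ and }0<a<\tfrac15.$$
For families of tensors, the constants must be independent of the parameters. Smallness is preserved by differentiation, and by products with tensors all of whose derivatives grow at most polynomially. If all derivatives of $T$ are bounded, then by interpolation on unit balls it suffices to check $k=0$. Since $\frac25-\frac14>\frac1{10}$, small tensors $T_1,T_2$ satisfy
\begin{equation}\label{product}
\int_{\{r\geq\varrho\}}|T_1||T_2|e^{r^2/4}+\int_{\{r=\varrho\}}|T_1||T_2|e^{r^2/4}\leq Ce^{-\varrho^2/10}.
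\end{equation}

The next lemma is a variant of the barrier argument in \cite[Lemma 2.9]{D} and \cite[Proposition 2]{Chan}.

\begin{lma}\label{barrier}
Let $\bar g$ be a metric and $V$ a vector field on $\{R_0\leq r<L\}$, $L\leq\infty$, with $\bar g-g_*$ and $V-X$ small. Let $0<a<\frac14$ and $B>0$. Suppose that $0\leq u\leq B$ is continuous and tends to $0$ as $r\to L$. Suppose also that wherever $u>0$ it is smooth and
$$\Delta_{\bar g}u-V(u)\geq-Br^{-2}u-Be^{-ar^2}.$$
Then $u\leq Ce^{-ar^2}$, with $C$ independent of $L$.
\end{lma}

\begin{proof}
Let $\mathcal A=\Delta_{\bar g}-V+Br^{-2}$ and $b=1+2Br^{-2}$. We have $|\na r|^2=1+O(r^{-2})$ and $\Delta r-V(r)=\frac r2+O(r^{-1})$. Hence
$$\mathcal Ae^{-ar^2}=\big(-a(1-4a)r^2+O(1)\big)e^{-ar^2},\qquad\mathcal Ab=-Br^{-2}+O(r^{-4}).$$
Choose $\varrho$ so that $\mathcal Ae^{-ar^2}\leq-e^{-ar^2}$ and $\mathcal Ab<0$ for $r\geq\varrho$. The function $q=u-Be^{a\varrho^2}e^{-ar^2}$ is nonpositive for $r\leq\varrho$, and $\mathcal Aq\geq0$ where $q>0$. If $q$ were positive somewhere, $q/b$ would attain a maximum $m>0$ at an interior point. There $q-mb$ has a zero maximum, so $0\geq\mathcal A(q-mb)>0$. Thus $q\leq0$.
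\end{proof}

Let $A=\{10^{-2}\leq r\leq2\}$ and $\eta(\lambda)=\|g^\lambda(0)-g_C\|_{C^2(A)}$. By (\ref{conical}), there is a smooth function $R(s)$, tending to infinity with $|s|$, such that $|R'|\leq1$ and
\begin{equation}\label{R}
\eta(\varrho e^{s/2})\leq e^{-\varrho^2}\quad\text{for }R_0\leq\varrho\leq R(s)+1.
\end{equation}
If $g_0$ has a rate $\beta$, we take $R(s)^2=\beta|s|/8$. This is allowed because the left side of (\ref{R}) is then at most $Ce^{-\beta|s|/4}$.

\begin{lma}\label{compare}
The tensors $g_s-g_*$ are small on $\{R_0\leq r\leq R(s)+1\}$. For a flow coming out of the cone, and for $g^*$ in place of $g$, they are small on $\{r\geq R_0\}$, uniformly for all $s$.
\end{lma}

\begin{proof}
Fix $s$ and a radius $\varrho$ in the stated range, and put $\tau=\varrho^{-2}$. We compare the flows $(g^*)^\varrho$ and $g^{\varrho e^{s/2}}$ on $A\times[0,\tau]$. At time $\tau$ they equal $\varrho^{-2}\delta_\varrho^*g_*$ and $\varrho^{-2}\delta_\varrho^*g_s$. At time $0$ they differ by at most $e^{-1/\tau}$ in $C^2$. By (\ref{ext}), all their derivatives are uniformly bounded.

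Let $h$, $\Gamma$ and $Q$ be the differences of their metrics, connections and $(3,1)$ curvature tensors, and let $Z^2=|h|^2+|\Gamma|^2+|Q|^2$. Norms and derivatives refer to the first flow. Kotschwar's inequalities \cite{K2} state that
$$|\partial_th|\leq CZ,\qquad|\partial_t\Gamma|\leq C(Z+|\na Q|),\qquad|\partial_tQ-\Delta Q-\dv U|\leq CZ$$
for a tensor $U$ with $|U|\leq CZ$.

Put $\e=10^{-2}$, $\kappa=\frac1{2\tau}$ and
$$\xi=\Big(e^{-\kappa(|r-1|-\e)_+}-e^{-\kappa(1-2\e)}\Big)_+,\qquad J(t)=\int_AZ^2\xi^2dv.$$
The Lipschitz function $\xi$ vanishes on $\partial A$. Integration by parts and Young's inequality give
\begin{align*}
J'&\leq CJ+\int_A\Big(-2|\na Q|^2\xi^2+4|\na Q||Q|\xi|\na\xi|+CZ|\na Q|\xi^2+CZ|Q|\xi|\na\xi|\Big)dv\\
&\leq CJ+(2+\e)\int_A|Q|^2|\na\xi|^2dv.
\end{align*}
As $R_0$ is large, $|\na r|^2\leq1+\e$ on $A$. Therefore
$$|\na\xi|^2\leq(1+\e)^2\kappa^2\xi^2+C\kappa^2e^{-2\kappa(1-2\e)},$$
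and $J'\leq\big((2+6\e)\kappa^2+C\big)J+C\kappa^2e^{-2\kappa(1-2\e)}$. Since $J(0)\leq Ce^{-2/\tau}$, we get
$$J(\tau)\leq Ce^{(1+3\e)/(2\tau)}e^{-(1-2\e)/\tau}\leq Ce^{-2\varrho^2/5}.$$
On $\{|r-1|\leq\e\}$ we have $\xi\geq\frac12$, so the $L^2$ norm of $h(\tau)$ there is at most $Ce^{-\varrho^2/5}$. Interpolation with the bounds on higher derivatives gives $|\na_C^kh(\tau)|\leq C_{k,a}e^{-a\varrho^2}$ on $\{r=1\}$ for every $a<\frac15$. Scaling back proves the lemma.
\end{proof}

We can now show that $g_*$ is a gradient expander up to a small error. It will replace the background expander that we do not have.

\begin{lma}\label{reference}
Let $f_*=-|X|^2_{g_*}-S_{g_*}-n$. Then $f_*=-\frac{r^2}4+O(1)$, and $K(g_*,X)$, $\na f_*-X$, $E(g_*,f_*)$ and $P(g_*,f_*)$ are small.
\end{lma}

\begin{proof}
The expansion of $f_*$ follows from (\ref{ext}). Let $g^*_s=e^{-s}\delta_{e^{s/2}}^*g^*(e^s)$. By Lemma \ref{compare}, $g_s^*-g_*$ is small. By (\ref{ext}) and the flow equation, its derivatives of all orders in space and in $s$ are bounded. Interpolation in $s\in[-1,1]$ shows that $K=K(g_*,X)=-\frac12\partial_sg_s^*|_{s=0}$ is small.

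We compute with $g_*$ and write $\equiv$ for equality up to a small tensor. By the Bianchi identity, $\Delta X+\Ric(X)=2\dv K-\na\tr K\equiv0$. With $\Delta_H=-(dd^*+d^*d)$, it follows that
$$\Delta_HX^\flat=\Delta X^\flat-\Ric(X,\cdot)\equiv-2\Ric(X,\cdot)\equiv\Lie_XX^\flat+X^\flat.$$
Thus $\omega=dX^\flat$ satisfies $\Delta_H\omega\equiv\Lie_X\omega+\omega$. Since $\na X=-\frac12\mathrm{Id}+O(r^{-2})$, we have $\Lie_X\omega+\omega=\na_X\omega+O(r^{-2}|\omega|)$. The Weitzenb\"ock formula, the bound $|\Rm|\leq Cr^{-2}$ and Kato's inequality now give
$$\Delta|\omega|-X(|\omega|)\geq-Cr^{-2}|\omega|-C_ae^{-ar^2}\qquad(a<\tfrac15)$$
wherever $\omega\neq0$. For the cone metric, $X$ is the gradient of $-r^2/4$. Hence $\omega=d\big((g_*-g_C)(X,\cdot)\big)=O(r^{-2})$, and all its derivatives are bounded. By Lemma \ref{barrier}, $\omega$ is small.

Consequently $\na_iX_j\equiv-R_{ij}-\frac12(g_*)_{ij}$. This gives
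$$\na|X|^2\equiv-2\Ric(X)-X,\qquad R_{ij}X^j=\na^j\na_iX_j-\na_i\dv X\equiv\tfrac12\na_iS.$$
So $\na f_*\equiv X$ and $E(g_*,f_*)\equiv K\equiv0$. Finally $\Delta f_*\equiv-S-\frac n2$, and hence $P(g_*,f_*)\equiv-S-n-|X|^2-f_*=0$.
\end{proof}

We modify $f_*$ on $\{R_0\leq r\leq R_0+1\}$ and extend it smoothly to $\bar M$ so that it vanishes on $M_{R_0}$. The conclusions of Lemma \ref{reference} are unaffected.

\section{Proof of Theorems \ref{blowdown} and \ref{blowup}}
Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define a metric $\hat g_s$ on $\bar M$ by $\hat g_s=g_s$ on $M_{R(s)}$ and
$$\hat g_s=g_*+\chi(r-R(s))(g_s-g_*)\quad\text{on }\{r\geq R(s)\}.$$
By Lemmas \ref{compare} and \ref{reference}, $\hat g_s-g_*$ and $K(\hat g_s,X)$ are small on $\{r\geq R_0\}$, and $K(g_s,X)$ is small on $\{R_0\leq r\leq R(s)+1\}$. So (\ref{rescaled}) and $|R'|\leq1$ give
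\begin{equation}\label{approx}
\partial_s\hat g_s=-2K(\hat g_s,X_s)+\Theta_s,
\end{equation}
where $\Theta_s$ is small and supported in $\{r\geq R(s)\}$.

\begin{lma}\label{potential}
For $L\geq R(s)+2$ there is a unique smooth function $f=f_{s,L}$ with
$$P(\hat g_s,f)=0\text{ on }M_L,\qquad f=f_*\text{ on }\partial M_L.$$
It depends smoothly on $s$. There are constants $C$ and $R_1>R_0+1$, independent of $s$ and $L$, such that $e^{-f}\leq Ce^{-f_*}$ on $M_L$ and $f-f_*$ is small on $\{R_1\leq r\leq L\}$.
\end{lma}

\begin{proof}
Put $P_*=P(\hat g_s,f_*)$ and $u=e^{-(f-f_*)/2}$. The problem becomes
\begin{equation}\label{ueq}
4\Delta_{f_*}u=(P_*+\log u^2)u,\qquad u|_{\partial M_L}=1.
\end{equation}
Small positive constants are subsolutions and large constants are supersolutions, so a smooth positive solution exists. The difference $\phi$ of two solutions $f_1,f_2$ satisfies
\begin{equation}\label{difference}
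2\Delta\phi-\langle\na(f_1+f_2),\na\phi\rangle-\phi=0,
\end{equation}
and vanishes by the maximum principle. The linearization $2\Delta_f-1$ is invertible under Dirichlet conditions, which gives the smooth dependence on $s$.

The function $P_*$ is small on $\{r\geq R_0\}$. On $M_{R_0}$ it equals $S_{g_s}$, which is at least $-\frac n2$. At an interior maximum of $u$ we have $\log u^2\leq-P_*$, so $u\leq C$. As $\log u^2$ has the sign of $u-1$, equation (\ref{ueq}) gives
$$4\Delta_{f_*}|u-1|\geq-C|P_*|\quad\text{where }u\neq1.$$
By Lemma \ref{barrier}, $|u-1|\leq C_ae^{-ar^2}$ on $\{R_0\leq r\leq L\}$ for all $a<\frac15$. Choose $R_1$ so that $u\geq\frac12$ for $r\geq R_1-1$. After rescaling a ball of radius $1/r$ to unit size, the coefficients of (\ref{ueq}) are bounded together with all their derivatives. Interior and boundary elliptic estimates on these balls lose only powers of $r$. Hence $u-1$ is small on $\{R_1\leq r\leq L\}$, and so is $f-f_*$.
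\end{proof}

We may assume that $R(s)\geq R_1+1$. Write $I_L$ for the functional (\ref{I}) on $M_L$, and $I_L^*$ for the value of (\ref{I}) at $(g_*,f_*)$ on $\{R_0\leq r\leq L\}$. Set
$$\mu_L(s)=I_L(\hat g_s,f_{s,L})-I_L^*,\qquad D_L(s)=\int_{M_L}|E(\hat g_s,f_{s,L})|^2e^{-f_{s,L}}dv_{\hat g_s}.$$

\begin{prop}\label{main}
There is a constant $C$, independent of $s$ and $L\geq R(s)+2$, such that
\begin{gather}
|\mu_L'(s)-2D_L(s)|\leq Ce^{-R(s)^2/10},\label{mono}\\
-C-C\Vol_{g_s}(M_{R_1})\leq\mu_L(s)\leq C.\label{bounds}
\end{gather}
\end{prop}

\begin{proof}
Write $f=f_{s,L}$, $E=E(\hat g_s,f)$ and $Y=\na f-X_s$. Then (\ref{approx}) reads
$$\partial_s\hat g_s=-2E+\Lie_Y\hat g_s+\Theta_s.$$
This tensor vanishes near $\partial M_L$, and $\partial_sf=0$ on $\partial M_L$, so (\ref{variation}) applies. Since $P=0$, we have $\dv(e^{-f}E)=0$ by (\ref{bianchi}). With $\nu$ the outer normal, we obtain
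$$\mu_L'=2D_L-2\int_{\partial M_L}E(\nu,Y)e^{-f}-\int_{M_L}\langle E,\Theta_s\rangle e^{-f}.$$
On $\{R_1\leq r\leq L\}$ the tensors $E$ and $Y$ are small and $e^{-f}\leq Ce^{r^2/4}$. Now (\ref{product}) gives (\ref{mono}).

Given a pair $(\bar g,\bar f)$ and $\varrho\geq R_1$, let $(\bar g,\bar f)^\varrho$ equal $(\bar g,\bar f)$ on $M_\varrho$ and
$$(g_*,f_*)+\chi(r-\varrho)(\bar g-g_*,\bar f-f_*)\quad\text{on }\{r\geq\varrho\}.$$
The number
$$\W_\varrho(\bar g,\bar f)=I_L\big((\bar g,\bar f)^\varrho\big)-I_L^*$$
does not depend on $L\geq\varrho+2$. Join $(\hat g_s,f)^\varrho$ to $(\hat g_s,f)$ by a straight segment. Its velocity $(h,\phi)$ is small, is supported in $\{r\geq\varrho\}$ and satisfies the boundary conditions of (\ref{variation}). Along the segment, $E$ and $P$ are small on $\{\varrho\leq r\leq L\}$ by Lemma \ref{reference}. Thus (\ref{variation}) and (\ref{product}) give
\begin{equation}\label{tail}
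|\mu_L(s)-\W_\varrho(\hat g_s,f)|\leq Ce^{-\varrho^2/10}.
\end{equation}

Take $\varrho=R_1$. The pair $(\hat g_s,f)$ is uniformly bounded in $C^2$ on $\{R_1\leq r\leq R_1+1\}$. On $M_{R_1}$ we use the second expression in (\ref{I}), the equation $P=0$ and the divergence theorem. The result is
$$\mu_L(s)=-\int_{M_{R_1}}e^{-f}dv_{g_s}+O(1).$$
Since $0<e^{-f}\leq C$ on $M_{R_1}$, this proves (\ref{bounds}).
\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{blowdown} and \ref{blowup}}]
Let $D(s)=\liminf D_L(s)$ as $L\to\infty$ through the integers. Proposition \ref{main} and Fatou's lemma give, for $s_1<s_2$,
\begin{equation}\label{total}
\int_{s_1}^{s_2}D\,ds\leq C+C\Vol_{g_{s_1}}(M_{R_1})+C\int_{s_1}^{s_2}e^{-R(s)^2/10}ds.
\end{equation}
In case $(\infty)$ we fix $s_1$ and let $s_2\to\infty$. In case $(0)$ we fix $s_2$ and let $s_1\to-\infty$, so we must bound
$$\Vol_{g_s}(M_{R_1})=t^{-n/2}\Vol_{g(t)}(\Omega_{R_1\sqrt t}).$$
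The contribution of $\Omega_{\sqrt t}$ is bounded by (\ref{vol}). By (\ref{Slower}), $t^{-n/2}dv_{g(t)}$ is nonincreasing. So the contribution of $\{\sqrt t\leq r\leq R_1\sqrt t\}$ is bounded by applying (\ref{ext}) at time $t/\Lambda$.

Put $\bar D(s)=\int_{s-1}^sD$. If $g_0$ has a rate, then $e^{-R(s)^2/10}=e^{-\beta|s|/80}$ is integrable, and (\ref{total}) shows that $\bar D(s)\to0$ as $|s|\to\infty$. In general, $R(s)\to\infty$ and (\ref{total}) show that the averages of the nonnegative function $\bar D$ tend to zero. Hence $\bar D\to0$ along a set of density one.

Let $\rho_0=R_1$. It remains to treat a rescaled limit $(N,g_\infty)$ at radius $\rho>\rho_0$ along times $t_i=e^{s_i}$ with $\bar D(s_i)\to0$. Choose $\sigma_i\leq s_i$ and $L_i\geq R(\sigma_i)+2$ such that
\begin{equation}\label{good}
s_i-\sigma_i\to0,\qquad D_{L_i}(\sigma_i)\to0.
\end{equation}
Let $\Psi_i=\psi_{\sigma_i}^{-1}\circ\Phi_i$, so that $r(\Psi_i(o))\to\rho$. We have $|\na r|\leq2$ on $\{R_0\leq r\leq R(\sigma_i)\}$, and $N$ is connected. So for large $i$, $\Psi_i$ is defined on any given compact subset of $N$ and maps it into a fixed $M_\varrho$. Moreover, $\Psi_i^*\hat g_{\sigma_i}\to g_\infty$ locally smoothly.

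By Lemma \ref{potential}, the functions $w_i=\exp(-\frac12f_{\sigma_i,L_i}\circ\Psi_i)$ are locally uniformly bounded, and $w_i(o)\geq c>0$. The equation $P=0$ says that
$$4\Delta w_i=Sw_i+w_i\log w_i^2$$
with respect to $\Psi_i^*\hat g_{\sigma_i}$. By elliptic estimates, a subsequence converges in $C^2_{loc}$ to a solution $w\geq0$ on $(N,g_\infty)$ with $w(o)>0$. Locally $\Delta w\leq Cw$, so $w>0$ by the strong minimum principle. Then $f=-2\log w$ is smooth, and (\ref{good}) gives $E(g_\infty,f)=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{typeIII}}]
By (\ref{ext}), the injectivity radius of $t_i^{-1}g(t_i)$ at $x_i$ is bounded below. Hamilton's compactness theorem \cite{H} gives a complete limit flow $g_\infty(t)$, $t>0$, with $t|\Rm|$ bounded. By (\ref{ext}), $g_\infty(1)$ has an end asymptotic to a component of the cone. By the theorems just proved, it is a gradient expander. Its potential has bounded Hessian, so it generates a self-similar flow. This flow agrees with $g_\infty(t)$, because complete Ricci flows of bounded curvature are unique both forward \cite{CZ} and backward \cite{K1} in time.
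\end{proof}

\section{Proof of Theorem \ref{breather}}
We first recall what is to be shown.

\begin{thm*}
Asymptotically conical expanding breathers and expanding solitons are gradient expanding solitons.
\end{thm*}

\begin{proof}
After translating time and scaling, we may assume that the breather is defined on $[1,\alpha]$. Extend it to all $t>0$ by $g(\alpha t)=\alpha\varphi^*g(t)$. The extension is smooth, since the flow equation determines all time derivatives from the metric.

Apply Theorem \ref{blowdown} to $\tilde g(t)=g(1+t)$, and choose $t_i\to\infty$ as in part (2). Write $1+t_i=\alpha^{k_i}\tau_i$ with integers $k_i$ and $\tau_i\in[1,\alpha]$. We may assume that $\tau_i\to\tau$. For $\Phi_i=\varphi^{-k_i}$ we have, locally smoothly,
$$t_i^{-1}\Phi_i^*\tilde g(t_it)\to\tau^{-1}g(\tau t).$$
If $g(\tau)$ is flat, then so is the whole flow, by \cite{CZ} and periodicity. Having Euclidean volume growth, it is the Gaussian expander on $\mathbb R^n$.

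Otherwise, pick a point $p$ where $g(\tau)$ has nonzero curvature. By (\ref{ext}), for a fixed large $\rho>\rho_0$ and all large $i$, the point $\Phi_i(p)$ lies outside $\{r\geq\rho\sqrt{t_i}\}$. Let $\Sigma'$ be a component of $\Sigma$, and put $\Sigma_i=\Phi_i^{-1}(\{\rho\sqrt{t_i}\}\times\Sigma')$. This hypersurface separates $p$ from an unbounded set. Its diameter with respect to $g(1)$ is uniformly bounded, by (\ref{ext}) and the uniform equivalence of the metrics $g(\tau_i)$ and $g(1)$.

Suppose that the $\Sigma_i$ leave every compact set. The injectivity radius of $g(1)$ tends to infinity at infinity. So for large $i$, $\Sigma_i$ lies in an embedded closed ball which misses $p$. The complement of this ball is connected, contradicting the separation property.

Hence a subsequence of points of $\Sigma_i$ converges to some $o\in M$, and $r(\Phi_i(o))/\sqrt{t_i}\to\rho$. Thus $(M,\tau^{-1}g(\tau))$ is a rescaled limit at radius $\rho$, and so it is a gradient expander. By \cite{CZ} and periodicity, $t^{-1}g(t)$ is isometric to this expander for every $t$.

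Now let an asymptotically conical metric satisfy (\ref{soliton}). Then $\Lie_Xg$ is bounded. Integrating it along minimizing geodesics shows that the distance $d$ from a fixed point changes at rate at most $C(1+d)$ along the integral curves of $X$. So $X$ is complete and generates a self-similar flow, which is a breather. Therefore $E(g,f)=0$ for some $f$, and $X-\na f$ is a Killing field.
\end{proof}

\section{Proof of Theorem \ref{entropy}}
\begin{proof}
Here $\psi_s$ and $g_s$ are defined on all of $\bar M$. By Lemma \ref{compare}, $g_s-g_*$ is small on $\{r\geq R_0\}$ for all $s$. So Lemma \ref{potential} and Proposition \ref{main} hold for all $s$ and all large $L$, with the constant function $R=L-2$.

The maximum principle applied to (\ref{ueq}) gives $|f_{s,L}-f_*|\leq\sup|P_*|$. This bound is uniform in $L$ and locally uniform in $s$. By elliptic estimates, $f_{s,L}$ subconverges locally smoothly as $L\to\infty$. The limit $f_s$ solves $P(g_s,f_s)=0$ on $\bar M$, and $f_s-f_*$ is small on $\{r\geq R_1\}$. By (\ref{difference}) there is only one such solution, so the whole family converges.

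Since $\W_\varrho$ depends only on the restriction of a pair to $M_{\varrho+1}$, we have $\W_\varrho(\hat g_s,f_{s,L})\to\W_\varrho(g_s,f_s)$ as $L\to\infty$. It follows from (\ref{tail}) that both limits in
\begin{equation}\label{Wdef}
\W(e^s):=\lim_{\varrho\to\infty}\W_\varrho(g_s,f_s)=\lim_{L\to\infty}\mu_L(s)
\end{equation}
exist and agree. By (\ref{bounds}), $\W$ is bounded above.

The contribution of $\{r\geq\varrho\}$ to $D_L(s)$ is at most $Ce^{-\varrho^2/10}$, by (\ref{product}). Hence $D_L(s)$ converges to $\int_{\bar M}|E(g_s,f_s)|^2e^{-f_s}dv_{g_s}$, and it is uniformly bounded on compact intervals of $s$. Integrating (\ref{mono}) and letting $L\to\infty$ gives
$$\W(e^{s_2})-\W(e^{s_1})=2\int_{s_1}^{s_2}\int_{\bar M}|E(g_s,f_s)|^2e^{-f_s}dv_{g_s}\,ds.$$
With $t=e^s$ and $f=f_s\circ\psi_s^{-1}$, this is the stated formula.
\end{proof}

\end{document}
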